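\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cX}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\av}[1]{\langle #1\rangle}

\title{On the number of collision-free periodic solutions\\ for Kepler type problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the Kepler problem in $\R^n$, $n\ge3$, has infinitely many periodic solutions without collisions under every periodic forcing of class $C^1$. In the plane this is false in general, but it holds for forcings of zero mean whose primitive encloses a nonzero signed area. For the repulsive problem with a continuous, nowhere vanishing forcing of amplitude $\lambda$, we find at least a constant times $\lambda^{3/4}$ periodic solutions, with an explicit constant. Other homogeneous forces and the restricted $N$-body problem are also considered.

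{\bf MSC 2020}: 34C25, 37J46, 70F05, 70K40.
\end{abstract}

\section{Introduction}

This paper concerns the $1$-periodic solutions $u:\R\to\R^n\setminus\{0\}$ of
\begin{equation}\label{main}
u''\pm\frac{u}{|u|^{q+1}}=\lambda h(t),
\end{equation}
where $n\ge2$, $q>1$, $\lambda>0$, and $h$ is continuous and $1$-periodic. The sign $+$ gives the attractive case and the sign $-$ the repulsive one. Solutions are always classical, so collisions are not allowed. We denote their number by $N(\lambda)$. A bar denotes the mean over $t\in[0,1]$, and when $\bar h=0$ we let $H$ be a periodic function with $H''=-h$.

Amster, Haddad, Ortega and Ure\~na \cite{AHOU}, and then Amster and Haddad \cite{AH}, bounded $N(\lambda)$ from below in terms of the topology of the curve $H$.

\begin{theorem}[\cite{AHOU,AH}]\label{old}
Let $q\ge2$ and $\bar h=0$, and let $\lambda$ be large.
\begin{enumerate}
\item If $n=2$ and the complement of $H$ has $r$ bounded components, then $N(\lambda)\ge r$. In the repulsive case $N(\lambda)\ge r+s$, where $s$ counts the different winding numbers of $H$ around these components, and generically $N(\lambda)\ge2r$.
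\item If $n=3$ and $H$ is a generic knot with tunnel number $t(H)$, then $N(\lambda)\ge2t(H)+1$.
\end{enumerate}
\end{theorem}

The count of critical points behind the second statement was also studied by Lipton \cite{Li}. For the attractive Kepler problem ($q=2$), later results for arbitrary forcing concern \emph{generalized} solutions, which may bounce at the origin. These were obtained for small forcing in \cite{BOZ} and without smallness in \cite{BDP}. Barutello, Ortega and Verzini \cite{BOV} and Zhao \cite{Zh} proved that there are infinitely many. Collision-free solutions have required symmetry, a small parameter as in \cite{BO}, or a large one as above; see the introduction of \cite{BDP}. To our knowledge, the existence of even one of them for arbitrary forcing was open.

We show that, for generic $h$, the number of solutions is much larger than Theorem \ref{old} suggests, whatever the topology of $H$.

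In section \ref{attractive} we prove our main result: \emph{in the attractive case with $q=2$ and $n\ge3$, one has $N(\lambda)=\infty$ for every $h\in C^1$ and every $\lambda$.} The same holds in the plane if $\bar h=0$ and $\int_0^1H'\wedge H''\ne0$, and in all dimensions if $1<q<3$, $q\neq2$. We leave aside the strong forces $q\ge3$, for which variational methods already give infinitely many solutions \cite{Go,Ma}.

As in \cite{Zh}, we look near the Kepler orbits of period $1/k$ with $k$ large. The problem reduces to finding critical points of a function on the manifold of these orbits. The new step is to identify the leading term of this function for every forcing, and to show that it has a persistent critical point away from the rectilinear orbits.

In section \ref{repulsive} we treat the repulsive case. If $h$ is continuous and never vanishes, we prove that
\[
N(\lambda)\ge\Big(\frac{\sqrt q}{\pi}\int_0^1|h|^{\kappa}\,dt-o(1)\Big)\lambda^{\kappa},\qquad \kappa=\frac{q+1}{2q}.
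\]
Such forcings are open and dense among the continuous ones of zero mean. Thus the generic bound $2r$ is replaced by one that tends to infinity.

In section \ref{examples} two examples show that the main result fails for $n=2$, and that the repulsive estimate, which is locally uniform in $h$, is sharp in that form. Section \ref{restricted} contains an application to the restricted $N$-body problem.

Some cases of Theorem \ref{old} are not improved here. In the attractive case we do not treat merely continuous $h$, nor the planar Kepler problem with $\int_0^1H'\wedge H''=0$. In the repulsive case we do not treat forcings with zeros.

\subsection{Preliminaries}

On $\R^{2n}$ we use $\omega=\sum dx_i\wedge dy_i$, $X_f=(\partial_yf,-\partial_xf)$ and $\{f,g\}=df(X_g)$, so that $\omega(X_f,\cdot)=df$. Hamiltonians are smooth in space, with spatial derivatives continuous and $1$-periodic in $t$. Order symbols for Hamiltonians include spatial derivatives, and are uniform in $t$ and on compact sets.

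Put $p=\lambda h$. For $a>0$, the substitution $u=ax$, $u'=a^{(1-q)/2}y$ turns the attractive equation into the system with Hamiltonian
\begin{equation}\label{scaled}
\cH=\nu^{-1}K-\sigma\,p(t)\cdot x,\qquad K=\frac{|y|^2}2-\frac{|x|^{1-q}}{q-1},
\end{equation}
where $\nu=a^{(q+1)/2}$ and $\sigma=a^{(q-1)/2}$.

Let $\chi$ be a small Hamiltonian of class $C^1$ in $t$, and let $\phi^s$ be its flow with $t$ frozen. The periodic change of variables $\phi^1$, which we call the \emph{change generated by $\chi$}, transforms $\cH$ into
\begin{equation}\label{lie}
\cH\circ\phi^1-\int_0^1\partial_t\chi\circ\phi^s\,ds
=\cH+\{\cH,\chi\}+\tfrac12\{\{\cH,\chi\},\chi\}-\partial_t\chi-\tfrac12\{\partial_t\chi,\chi\}+\cdots
\end{equation}

\section{The attractive case}\label{attractive}

\begin{theorem}\label{thmA}
Let $h\in C^1$ and $\lambda>0$. In each of the following cases, the attractive problem \eqref{main} has infinitely many $1$-periodic solutions:
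\begin{enumerate}
\item[(a)] $q=2$ and $n\ge3$;
\item[(b)] $q=2$, $n=2$, $\bar h=0$ and $\int_0^1H'\wedge H''\,dt\ne0$;
\item[(c)] $1<q<3$, $q\ne2$ and $n\ge2$.
\end{enumerate}
\end{theorem}

In (a) and (c) the mean of $h$ is arbitrary. The solutions will come from orbits of \eqref{scaled} that stay in a fixed compact subset of $\{x\ne0\}$, along a sequence $a\to0$. Hence they have no collisions and tend uniformly to the origin, so infinitely many of them are distinct.

\subsection{Reduction to a function on a manifold}

The following lemma adapts the averaging method of Moser \cite{Mo} and Weinstein \cite{We} to frequencies that tend to infinity.

Let $M\subset\R^{2n}$ be open. Let $I:M\to\R^d$ be a submersion whose components commute and have $2\pi$-periodic flows, and call $g_s$, $s\in\R^d$, the resulting torus action. Assume that $K=\Phi(I)$ and that $B=D^2\Phi(I^0)$ is invertible. Let $D$ be a compact domain, with smooth or empty boundary, in $\Sigma=I^{-1}(I^0)$. We write $\|\cdot\|$ for the $C^2$ norm on a fixed compact invariant neighbourhood of $D$.

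\begin{lemma}\label{reduction}
Consider a sequence of Hamiltonians $\nu^{-1}K+\eps f_t+R_t$, indexed by $k$, with $\nu,\eps\to0^+$ and $\Omega:=\nu^{-1}\nabla\Phi(I^0)\in2\pi\Z^d$. Assume that $f_t$ is invariant under the torus and converges, uniformly in $t$, to a limit whose time average is $f$. Put $\tilde R_t=R_t\circ g_{t\Omega}$. Assume that, for some sequence $\alpha>0$ with $\alpha=o(\nu)$ and $\alpha^2=O(\nu\eps)$,
\begin{equation}\label{hypR}
\sup_t\|R_t\|=O(\alpha),\qquad \sup_{0\le t\le1}\Big\|\int_0^t\tilde R\Big\|=o(\alpha),\qquad \Big\|\int_0^1\tilde R\Big\|=o(\eps).
\end{equation}
Then there are functions $F_k\to f$ in $C^1(D)$ such that, for large $k$, each interior critical point of $F_k$ gives a $1$-periodic orbit in the chosen neighbourhood.
\end{lemma}

\begin{proof}
\emph{Step 1: fixing the actions.} Choose tubular coordinates $c(\xi,\iota)$ near $D$, with $c(\xi,0)=\xi\in\Sigma$ and $I(c(\xi,\iota))=I^0+\iota$. Take initial points $w_0=c(\xi,\nu J)$ with $J$ in a small fixed ball. Write the orbit as $g_{t\Omega}z(t)$, so that $w_1=z(1)$ is the image of $w_0$ under the time-one map. With $j=(I(z)-I^0)/\nu$ and $Z_i=X_{I_i}$,
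\begin{equation}\label{zj}
z'=\sum_i\beta_i(j)Z_i(z)+\eps X_{f_t}(z)+X_{\tilde R_t}(z),\qquad j'=\nu^{-1}\{I,\tilde R_t\}(z),
\end{equation}
where $\beta(j)=\nu^{-1}(\nabla\Phi(I^0+\nu j)-\nabla\Phi(I^0))$.

As a system in the independent unknowns $(z,j)$, \eqref{zj} converges in $C^1$ to $z'=\sum(Bj)_iZ_i(z)$, $j'=0$. Hence $w_1\to g_{BJ}\xi$ in $C^1$ as a function of $(\xi,J)$. Consider the $d$ equations
\begin{equation}\label{orth}
(w_1-w_0)\cdot Z_i(w_0)=0.
\end{equation}
Their limit has the nondegenerate solution $J=0$, so they have a solution $J(\xi)$ that tends to $0$ in $C^1$. From now on $J=J(\xi)$. Then $w_0$ and $w_1$ converge in $C^1$ to the inclusion of $D$.

\emph{Step 2: the function.} Let $\theta=\frac12\omega(w_1-w_0,\,dw_0+dw_1)$. We have
\[
2\theta=\omega(w_1,dw_1)-\omega(w_0,dw_0)+d\big(\omega(w_1,w_0)\big).
\]
A Hamiltonian time-one map changes a primitive of $\omega$ by an exact form, so $\theta=\eps\,dF_k$ for some function $F_k$.

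Suppose that $\theta$ vanishes at $\xi$. Then $w_1-w_0$ lies in the $\omega$-orthogonal of the image of $dw_0+dw_1$. This is a $d$-dimensional space close to $(T_\xi\Sigma)^\omega=\operatorname{span}\{Z_i(\xi)\}$. By \eqref{orth}, $w_1=w_0$.

\emph{Step 3: the limit.} Write $z(t)=g_{s(t)}w(t)$, where $s'=\beta(j)$ and $s(0)=0$. Both $s(t)$ and $z(t)-w_0$ are $o(1)$, and
\begin{equation}\label{weq}
w'=\eps X_{f_t}(w)+X_{\tilde R_t}(w_0)+O\big(\alpha(|s|+|z-w_0|)\big).
\end{equation}
In particular $w(t)-w_0=O(\eps+\alpha)$. Moreover,
\begin{equation}\label{disp}
w_1-w_0=\sum_is_i(1)Z_i(w_0)+\big(w(1)-w_0\big)+o(|s(1)|),
\end{equation}
so \eqref{orth} gives $s(1)=O(|w(1)-w_0|)$.

By \eqref{zj} and the first two conditions in \eqref{hypR}, $j(t)-J=o(\alpha/\nu)$. Thus $s(t)=t\,s(1)+o(\alpha/\nu)$, and
\[
|s(t)|+|z(t)-w_0|=O(\eps)+o(\alpha/\nu).
\]
Since $\alpha^2=O(\nu\eps)$, the error in \eqref{weq} is $o(\eps)$. Integrating and using the last condition in \eqref{hypR}, we get $w(1)-w_0=\eps X_f(\xi)+o(\eps)$. Hence also $s(1)=O(\eps)$.

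Finally, $\omega(Z_i,\cdot)$ vanishes on $T\Sigma$, so \eqref{disp} gives $dF_k\to df$ uniformly on $D$. It remains to add a suitable constant to $F_k$ on each component of $D$.
\end{proof}

\subsection{Exponent $q\ne2$}

We use the resonant tori that were continued under small perturbations in \cite{BDF,BFP}.

\begin{proof}[Proof of Theorem \ref{thmA}(c)]
On the set of noncircular, nonrectilinear orbits with $K<0$, let $I_1$ be the radial action and $I_2=|x\wedge y|$. Their flows preserve the plane of motion, where they are the usual action variables, so they generate a torus action. By scaling, $K=\Phi(I_1,I_2)$ with $\Phi$ homogeneous of negative degree.

The angle between consecutive pericentres is $\Theta=2\pi\,\partial_2\Phi/\partial_1\Phi$, a smooth function of $I_1/I_2$. Its limits at circular and at rectilinear orbits are $2\pi/\sqrt{3-q}$ and $2\pi/(3-q)$ \cite[\S8]{Ar}, and these are different. So we can choose $I^0$ where $\Theta/2\pi\in\mathbb Q\setminus\Z$ and $\Theta$ has nonzero derivative. Near $I^0$ the direction of $\nabla\Phi$ varies with $I_1/I_2$ and its length varies along rays, both at a nonzero rate. Thus $D^2\Phi(I^0)$ is invertible. There is a sequence $\nu\to0$ with $\nabla\Phi(I^0)/\nu\in2\pi\Z^2$, and $\Sigma$ is compact.

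Along the flow of $K$ we have $x(t+\tau)=\mathsf Rx(t)$, where $\tau$ is the radial period and $\mathsf R$ is the rotation by $\Theta$ in the plane of motion. On this plane $\mathsf R-1$ is invertible. Hence
\[
W=(\mathsf R-1)^{-1}\int_0^\tau x(t)\,dt
\]
is smooth near $\Sigma$ and satisfies $\{W,K\}=x$. The change generated by $-\nu\sigma\,p\cdot W$ transforms \eqref{scaled} into $\nu^{-1}K+O(\nu\sigma)$.

Apply Lemma \ref{reduction} with $D=\Sigma$, $f_t=0$, $\eps=\nu$ and $\alpha=\nu\sqrt\sigma$. A maximum of $F_k$ gives the required orbit.
\end{proof}

\subsection{Exponent $q=2$}

We may assume $p\not\equiv0$, since otherwise circular orbits prove the theorem. Take $\nu^{-1}=\sigma^{-3}=2\pi k$. On $M=\{K<0,\ x\wedge y\ne0\}$ put $r=|x|$ and
\[
\Lambda=(-2K)^{-1/2},\qquad L_{ij}=x_iy_j-x_jy_i,\qquad A=\Lambda\big((|y|^2-r^{-1})x-(x\cdot y)y\big).
\]
The function $\Lambda$ generates a circle action whose orbits are the Kepler ellipses. We write $\av{\cdot}$ for the average over this action, and we take $I=\Lambda$, $\Phi(\Lambda)=-1/(2\Lambda^2)$ and $\Sigma=\{\Lambda=1\}$. The matrix $L$ and the Runge--Lenz vector $A$ are invariant. They satisfy the classical relations
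\begin{equation}\label{so}
\{A_i,A_j\}=L_{ij},\qquad \{A_l,L_{ij}\}=A_i\delta_{jl}-A_j\delta_{il},
\end{equation}
and brackets of entries of $L$ are linear in $L$.

Let $\cL_j$ be the space of products of $\Lambda^j$ with a linear function of $A$ if $j$ is odd, and with a linear function of $L$ if $j$ is even. Then $\{\cL_i,\cL_j\}\subset\cL_{i+j}$.

Differentiation along the Kepler flow shows that
\[
W_0=\frac{2r^2y-(x\cdot y)x}{4K}\qquad\text{satisfies}\qquad\{W_0,K\}=x+\tfrac32\Lambda A.
\]
In particular $\av x=-\frac32\Lambda A$. Define
\[
W=W_0-\av{W_0},\qquad Q=\tfrac12\av{\{p\cdot x,\,p\cdot W\}},\qquad P(t)=\int_0^tp.
\]

\begin{lemma}\label{normal}
There are $m\in\{1,\dots,5\}$ and periodic changes of variables, tending to the identity as $\sigma\to0$, that transform \eqref{scaled} into
\begin{equation}\label{nf}
\sigma^{-3}K+\sum_{j=m}^5\sigma^j\ell_j+\sigma^5Q+\sigma^4p'\cdot W+\sigma^5G+O(\sigma^6).
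\end{equation}
Here $\ell_j(t)\in\cL_j$ and $G$ do not depend on $\sigma$, $\av G=0$, and $\bar\ell_m\ne0$ if $m\le4$. If $\bar p\ne0$, then $m=1$. If $\bar p=0$ and $\int_0^1P\wedge p\ne0$, then $m=2$.
\end{lemma}

\begin{proof}
By \eqref{lie}, the change generated by $-\sigma^4p\cdot W$ gives
\[
\sigma^{-3}K+\tfrac32\sigma\Lambda\,p\cdot A+\sigma^4p'\cdot W+\tfrac12\sigma^5\{p\cdot(x+\av x),\,p\cdot W\}+O(\sigma^8).
\]
The bracket of an invariant function with a function of zero average has zero average. So the coefficient of $\sigma^5$ has average $Q$, and we have an expression of the form \eqref{nf} with $m=1$.

Suppose we have such an expression with $m\le4$ and $\bar\ell_m=0$. Then $\chi=\sigma^m\int_0^t\ell_m$ is periodic and commutes with $K$. The change it generates removes $\sigma^m\ell_m$. Up to $O(\sigma^6)$, it adds only terms in $\sigma^j\cL_j$ with $j>m$ and, if $m=1$, the term $\sigma^4\{p'\cdot W,\chi\}$, which has zero average and order $\sigma^5$. So we obtain \eqref{nf} with $m+1$ in place of $m$. We stop when $\bar\ell_m\ne0$ or $m=5$.

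If $\bar p=0$, the first of these steps produces
\[
\ell_2=\tfrac98\Lambda^2\{p\cdot A,P\cdot A\}=\tfrac98\Lambda^2\,p\cdot LP.
\]
Its time average vanishes only if $\int_0^1P\wedge p=0$.
\end{proof}

The term $Q$ is the quadratic Stark effect. Its quantum counterpart is due to Solov'ev \cite{So}. We need the exact coefficients, so we include the computation.

\begin{lemma}\label{stark}
On $\Sigma$,
\[
-16\,Q=(8-3|A|^2)|p|^2+21|Lp|^2+9(p\cdot A)^2 .
\]
\end{lemma}

\begin{proof}
Choose axes in which $A=(e,0,\dots,0)$ and $L_{12}=\eta=\sqrt{1-e^2}$. In terms of the eccentric anomaly $E$, the first two coordinates are
\[
x=(\cos E-e,\ \eta\sin E),\qquad ry=(-\sin E,\ \eta\cos E),
\]
and the others vanish. Also $r=1-e\cos E$, $x\cdot y=e\sin E$, and averages are taken with respect to $r\,dE/2\pi$. At $K=-\frac12$,
\[
\{p\cdot x,p\cdot W_0\}=-r^2|p|^2+\tfrac12(p\cdot x)^2-2r^2(p\cdot y)^2+(x\cdot y)(p\cdot x)(p\cdot y).
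\]
The terms in $p_1p_2$ are odd in $E$, and the remaining averages are
\begin{gather*}
\av{r^2}=1+\tfrac32e^2,\qquad \av{x_1^2}=\tfrac12+2e^2,\qquad\av{x_2^2}=\av{r^2y_2^2}=\tfrac12\eta^2,\\
\av{r^2y_1^2}=\tfrac12,\qquad\av{(x\cdot y)x_1y_1}=\tfrac12e^2,\qquad\av{(x\cdot y)x_2y_2}=0 .
\end{gather*}
Since $|Lp|^2=\eta^2(p_1^2+p_2^2)$, this gives
\[
\av{\{p\cdot x,p\cdot W_0\}}=-(1+\tfrac32e^2)|p|^2-\tfrac34|Lp|^2+\tfrac34(p\cdot A)^2 .
\]
Next, $\av{r^2y}=(0,-e\eta)$ and $\av{(x\cdot y)x}=(0,e\eta/2)$. Thus $\av{W_0}=-\frac54\Lambda^3LA$, where the power of $\Lambda$ follows by scaling. By \eqref{so},
\[
\av{\{p\cdot x,p\cdot\av{W_0}\}}=\tfrac{15}8\{p\cdot A,p\cdot LA\}=\tfrac{15}8\big((p\cdot A)^2-e^2|p|^2+|Lp|^2\big).
\]
The difference of the last two displays is $2Q$.
\end{proof}

For a positive semidefinite symmetric matrix $T$, define
\[
f_T=3(1-|A|^2)\tr T+21\tr(LTL^{\top})+9\,TA\cdot A .
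\]
Lemma \ref{stark} gives $-16\,\bar Q=5\tr T+f_T$ with $T=\int_0^1pp^\top dt$.

Let $V$ be the compact manifold of orthonormal pairs $(\xi,\zeta)$ in $\R\times\R^n$, with coordinates numbered from $0$ to $n$. Moser's regularization \cite{Mo} is the map
\[
\xi=(1-r,\ ry),\qquad\zeta=\big(-x\cdot y,\ (x\cdot y)y-x/r\big).
\]
It satisfies $L_{ij}=\xi_i\zeta_j-\xi_j\zeta_i$ and $A_i=\xi_i\zeta_0-\xi_0\zeta_i$, so $L$ and $A$ extend smoothly to $V$. It identifies $\Sigma$ with $V\setminus C$, where $C=\{L=0\}=\{|A|=1\}$ is the set of collision orbits. The map $A:C\to S^{n-1}$ is a submersion.

Put $D_\delta=\{|A|\le1-\delta\}\subset\Sigma$. We call a function $f$ on $V$ \emph{good} if, for some $\delta\in(0,1)$, every function sufficiently close to $f$ in $C^1(D_\delta)$ has a critical point in the interior of $D_\delta$. Clearly $f$ is good if its maximum is not attained on $C$.

\begin{lemma}\label{good}
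\begin{enumerate}
\item For $n\ge2$, every nonzero linear function of $L$ is good.
\item For $n\ge3$, the function $f=b\cdot A+f_T$ is good whenever $b\in\R^n$, $T\ge0$ and $(b,T)\ne(0,0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A nonzero linear function of $L$ vanishes on $C$ and has a positive maximum. This proves the first claim.

For the second, let $t_1\ge t_2\ge\cdots$ be the eigenvalues of $T$, and put $\mu=3\tr T+21(t_1+t_2)$. The quantity $\tr(LTL^\top)$ equals $1-|A|^2$ times the trace of $T$ on the plane of the orbit. Therefore
\begin{equation}\label{fT}
0\le f_T\le\mu .
\end{equation}
We may assume that $f$ attains its maximum at a point of $C$, where $A=A_*$.

\emph{Step 1: $b$ is large.} Let $v$ maximize $Tv\cdot v$ among the unit vectors orthogonal to $A_*$. Put $\tau_1=TA_*\cdot A_*$ and $\tau_2=Tv\cdot v$. Then $\tau_2\ge t_2$ by the minimax principle. Also $\tau_1+\tau_2\ge t_1$, because some plane through $A_*$ contains a top eigenvector.

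On the orbits in the plane of $A_*$ and $v$ with $A=eA_*$, $0\le e\le1$,
\[
f=e\,b\cdot A_*+9e^2\tau_1+(1-e^2)\big(3\tr T+21(\tau_1+\tau_2)\big).
\]
The derivative at $e=1$ must be nonnegative, so $b\cdot A_*\ge6\tr T+24\tau_1+42\tau_2$. Consequently
\[
|b|\ge30t_1,\qquad\max f\ge6\tr T+33t_1+9t_2 .
\]
It follows that $|b|>18t_1$ and $\max f>\mu$. Both inequalities also hold when $T=0$, since then $b\ne0$.

\emph{Step 2: no critical point of $f$ on $C$ has its value in $[0,\mu]$.} On $C$ we have $f=b\cdot A+9TA\cdot A$. The critical points of this function on $S^{n-1}$ satisfy $(\rho-18T)A=b$ for some $\rho\in\R$. As $|b|>18t_1$, we have $\rho\notin[0,18t_1]$. On each of the two remaining half-lines, $|(\rho-18T)^{-1}b|$ is strictly monotone. So there are only two critical points on $S^{n-1}$. They are the maximum, whose value exceeds $\mu$, and the minimum, whose value is at most $-|b|+9t_1<0$.

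\emph{Step 3: topology.} The sets $U_\pm=\{\pm b\cdot A>0\}$ are contractible in $V$. Indeed, take $b$ along the first axis, so that $b\cdot A=|b|(\xi_1\zeta_0-\xi_0\zeta_1)$. Shrinking the other coordinates to zero and orthonormalizing deforms $U_\pm$ into a circle, and $V$ is simply connected for $n\ge3$.

On the other hand, the Stiefel manifold $V$ has dimension $2n-1$ and $H^{n-1}(V;\Z_2)\ne0$. By Poincar\'e duality it has a nonzero cup product of two classes of positive degree. Hence $V$ is not the union of two open sets that are contractible in $V$.

\emph{Step 4: conclusion.} By Step 2 we can choose a small $\delta>0$ such that $df\ne0$ on the compact set
\[
Y=\{|A|\ge1-3\delta,\ -2\delta\le f\le\mu+2\delta\}.
\]
Fix a cut-off function $\psi$ supported in the interior of $D_\delta$ and equal to $1$ on $D_{2\delta}$. For $F$ close to $f$ in $C^1(D_\delta)$, the function $\hat F=f+\psi(F-f)$ on $V$ satisfies $|\hat F-f|<\delta$, and $d\hat F\ne0$ on $Y$.

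Suppose that $\hat F$ has no critical value in $[-\delta,\mu+\delta]$. Then the open set $\{\hat F<\mu+\delta\}$ can be deformed into $\{\hat F\le-\delta\}$, which lies in $U_-$ by \eqref{fT}. So this open set is contractible in $V$. Again by \eqref{fT}, it contains $V\setminus U_+$. This contradicts Step 3.

Thus $\hat F$ has a critical point with value in $[-\delta,\mu+\delta]$. This point is not in $Y$, so it has $|A|<1-3\delta$, and there $\hat F=F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}(a),(b)]
In \eqref{nf}, let $f=\bar\ell_m$ if $m\le4$, and $f=\bar\ell_5+\bar Q$ if $m=5$. On $\Sigma$ there are three possibilities:
\begin{itemize}
\item if $m=2$ or $4$, then $f$ is a nonzero linear function of $L$;
\item if $m=1$ or $3$, then $f=b\cdot A$ with $b\ne0$;
\item if $m=5$, then $-16f=5\tr T+b\cdot A+f_T$ with $T\ne0$.
\end{itemize}
In case (b) we have $\int_0^1P\wedge p=\lambda^2\int_0^1H'\wedge H''$, so $m=2$. Hence in both (a) and (b) the function $f$ is good, by Lemma \ref{good}. Fix the corresponding $D=D_\delta$.

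We apply Lemma \ref{reduction} with $\eps=\sigma^m$ and $\alpha=\sigma^4$. The term $\eps f_t$ is $\sum\sigma^j\ell_j+\sigma^5Q$, and $R=\sigma^4p'\cdot W+\sigma^5G+O(\sigma^6)$. We have $\alpha=o(\nu)$ and $\alpha^2/\nu=\sigma^5=O(\eps)$. Since $\av W=0$ and $\av G=0$, the Riemann--Lebesgue lemma gives the second condition in \eqref{hypR}. It also gives
\[
\int_0^1\tilde R=\sigma^4\Gamma_k+o(\sigma^5),\qquad\Gamma_k=\int_0^1p'(t)\cdot W\circ g_{2\pi kt}\,dt .
\]

Expand $W\circ g_s=\sum_{j\ne0}W_je^{ijs}$, where $\sum\|W_j\|<\infty$ by smoothness. Then $\Gamma_k=\sum_jW_j\cdot\widehat{p'}(-jk)$. The inequalities of Minkowski and Bessel give $\sum_k\|\Gamma_k\|^2<\infty$. Hence $\|\Gamma_k\|\le k^{-1/2}$ for infinitely many $k$. As $\sigma=(2\pi k)^{-1/3}$, along these $k$ we have $\|\Gamma_k\|=o(\sigma)$, and the last condition in \eqref{hypR} holds.

Since $f$ is good, $F_k$ has an interior critical point for all large $k$ in this sequence. It gives a $1$-periodic solution with $|u(t)|$ comparable to $k^{-2/3}$ for all $t$.
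\end{proof}

\section{The repulsive case}\label{repulsive}

\begin{theorem}\label{thmR}
Let $q>1$ and $\kappa=(q+1)/(2q)$. If $h$ is continuous and never vanishes, then the repulsive problem \eqref{main} satisfies
\[
N(\lambda)\ge\Big(\frac{\sqrt q}\pi\int_0^1|h(t)|^\kappa\,dt-o(1)\Big)\lambda^\kappa\qquad\text{as }\lambda\to\infty .
\]
The estimate is uniform on compact sets, in the uniform norm, of such forcings.
\end{theorem}

Some hypothesis on $h$ is needed: if $\bar h=0$ and $H$ lies on a line, there are no solutions \cite[\S4]{AH}.

Our solutions oscillate rapidly along the ray opposite to $h(t)$. For scalar singular equations, such multiplicity is usually derived from the Poincar\'e--Birkhoff theorem; see for instance \cite{BFG}. We instead follow Birkhoff's construction of two periodic billiard orbits \cite{Bi}, maximizing over the times of the oscillations after minimizing over their directions. This requires no derivative of $h$.

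With $s=\lambda^\kappa t$ and $u=\lambda^{-1/q}x$, we seek $\lambda^\kappa$-periodic solutions of
\begin{equation}\label{slow}
\ddot x=\frac x{|x|^{q+1}}-a(s)e(s),\qquad a(s)=|h(\lambda^{-\kappa}s)|,\quad e(s)=-\frac{h(\lambda^{-\kappa}s)}{a(s)} .
\end{equation}
The Lagrangian is $\frac12|\dot x|^2-|x|^{1-q}/(q-1)-a\,e\cdot x$. On intervals of bounded length, $a$ and $e$ vary by $o(1)$.

If $a$ and $e$ are frozen, the motions $x=re$ satisfy $\ddot r=-U'(r)$, where $U=r^{1-q}/(q-1)+ar$. Schaaf's criterion \cite{Sc} states that the period $T$ has positive derivative with respect to the energy $E$ if $U''>0$ and $5(U''')^2-3U''U''''>0$. As observed in \cite{RT}, it applies here: the last expression equals $q^2(q+1)(2q-1)r^{-2q-4}$. Thus $T$ increases from $2\pi a^{-\kappa}/\sqrt q$ to $\infty$.

Let $S_a(T)$ be the action of one oscillation of period $T$. Then $S_a'=-E$, so $S_a''<0$. The quantity $\oint\dot r^2=S_a+ET$ increases from $0$ to $\infty$. Let $T_c(a)$ and $E_c(a)$ be the period and energy at which it equals $c$, and put
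\[
\mathcal N(c)=\int_0^{\lambda^\kappa}\frac{ds}{T_c(a(s))}=\lambda^\kappa\int_0^1\frac{dt}{T_c(|h(t)|)} .
\]

Fix $0<c_1<c_2$. For an integer $k\in[\mathcal N(c_2),\mathcal N(c_1)]$, choose $c\in[c_1,c_2]$ with $\mathcal N(c)=k$. We measure lengths of time intervals with the clock $y(s)=\int_0^sds'/T_c(a(s'))$, so a full period has length $k$. Note that $k\to\infty$ with $\lambda$. All constants and all terms $o(1)$ below depend only on $q$, $n$, $c_1$, $c_2$, the bounds for $|h|$, and the modulus of continuity of $h$.

Fix $\delta\in(0,\frac12)$ such that $(1-\delta)T_c(a)>2\pi a^{-\kappa}/\sqrt q$ for all the values of $a$ and $c$ involved. Let $\cX$ be the set of sequences $\mathbf s=(s_j)_{j\in\Z}$ such that
\[
s_{j+k}=s_j+\lambda^\kappa,\qquad d_j:=y(s_{j+1})-y(s_j)\in[1-\delta,1+\delta].
\]
In the coordinates $y(s_j)$, this is a convex subset of $\R^k$. The shift of indices acts freely on it, with compact quotient. We call the intervals $[s_j,s_{j+1}]$, taken modulo $\lambda^\kappa$, the \emph{arcs} of $\mathbf s$.

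\begin{lemma}\label{arcs}
For large $\lambda$ there is a shift-invariant $C^1$ function $\cA$ on $\cX$ with the following properties.
\begin{enumerate}
\item Each interior critical point gives a periodic solution of \eqref{slow} for which the local maxima of $|x|$ are exactly the points $s_j$.
\item There are constants $b_1,b_2>0$ such that, if $\mathbf s'$ is obtained from $\mathbf s$ by replacing a bounded number of arcs, then
\begin{equation}\label{local}
\cA(\mathbf s')-\cA(\mathbf s)\ge b_1\sum_{\rm old}(d_j-1)^2-b_2\sum_{\rm new}(d_j'-1)^2-o(1).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(\theta_j)$ be a $k$-periodic sequence of unit vectors, with $\theta_j$ in a spherical cap of small fixed radius centred at $e(s_j)$. On $[s_j,s_{j+1}]$ we solve \eqref{slow} with the conditions
\[
x(s_i)\in\R_+\theta_i,\qquad\dot x(s_i)\cdot\theta_i=0\qquad(i=j,j+1).
\]
For frozen coefficients and $\theta_j=\theta_{j+1}=e$, a solution is $re$, where $r$ makes one oscillation from maximum to maximum.

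The linearized problem at this solution splits into two parts. The transverse part is $\ddot w=r^{-q-1}w$ with Dirichlet conditions, and it has only the zero solution. The radial part is $\ddot w=-qr^{-q-1}w$ with Neumann conditions. There $w$ must be a multiple of the derivative of $r$ with respect to its initial value, and $dT/dE\ne0$ forces $w=0$.

The frozen solutions form a compact family. So the implicit function theorem gives, for small caps and large $\lambda$, a locally unique solution $C^2$-close to $re$. Its action $S_j$ is $C^1$ in the times and smooth in the directions, and
\begin{equation}\label{dS}
dS_j=\big[\,|x|\,\dot x\cdot d\theta-\mathcal E\,ds\,\big]_{s_j}^{s_{j+1}},
\end{equation}
where $\mathcal E$ is the energy.

At the frozen solution, the gradient of $S_j$ in $(\theta_j,\theta_{j+1})$ vanishes. The Hessian at $(v,v')$ is $(\max r)^2$ times the minimum of $\int(|\dot w|^2+r^{-q-1}|w|^2)$ with boundary values $v,v'$. This form is positive definite. By time reversal it equals $\alpha(|v|^2+|v'|^2)-2\beta\,v\cdot v'$, so $\alpha>|\beta|$.

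Hence, on the product of the caps, the Hessian of $\sum_{j=1}^kS_j$ is positive definite and uniformly diagonally dominant. In particular there is a unique minimizer. We define $\cA(\mathbf s)$ to be the minimum value.

At the minimizer, let $\rho$ be the largest of the distances from $\theta_i$ to $e(s_i)$, attained at $i=j$. At the centres of the caps every component of the gradient is $o(1)$. By diagonal dominance, the derivative in $\theta_j$ in the direction away from $e(s_j)$ is at least a positive constant times $\rho$, minus $o(1)$. This derivative cannot be positive, so $\rho=o(1)$. Thus the minimizer is interior and depends continuously on $\mathbf s$. It follows that $\cA$ is $C^1$, with differential given by the time derivatives in \eqref{dS}.

At a critical point, \eqref{dS} shows that the two solutions meeting at $s_j$ have the same value $\Omega$ of $|x|\dot x$ and the same energy. Their radii therefore give the same value to
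\[
r\longmapsto\frac{|\Omega|^2}{2r^2}+\frac{r^{1-q}}{q-1}+a\,r\,e\cdot\theta_j .
\]
We have $\Omega=o(1)$ and $e\cdot\theta_j=1-o(1)$, and both radii exceed $a^{-1/q}$ by a fixed amount. On this range the function is strictly increasing. So the radii agree, and the pieces join into a solution. Its closeness to the frozen oscillations in $C^2$ identifies the local maxima of $|x|$. This proves the first claim.

For the second, suppose that $\theta_i=e(s_i)+o(1)$, and put $a=a(s_j)$. Then $S_j=S_a(d_jT_c(a))+o(1)$. Taylor's formula at $T_c(a)$ gives
\[
S_j+\int_{s_j}^{s_{j+1}}E_c(a(s))\,ds-c=-\Delta_j+o(1),\qquad b_1(d_j-1)^2\le\Delta_j\le b_2(d_j-1)^2 .
\]
The terms added to $S_j$ have a sum that does not depend on $\mathbf s$. To bound $\cA(\mathbf s)$ from above, use the minimizing directions of $\mathbf s'$ at the common points, and $e(s_j)$ at the others. The common arcs cancel in the difference, and \eqref{local} follows.
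\end{proof}

\begin{lemma}\label{gaps}
Uniformly for $\mathbf s\in\cX$ and $j\in\Z$,
\[
b_1(d_j-1)^2\le\max\cA-\cA(\mathbf s)+o(1).
\]
\end{lemma}

\begin{proof}
Fix a large even integer $M$, and take a block $B$ of $M$ consecutive arcs containing the $j$-th. Let $M+m$ be the integer nearest to its length, so that $|m|\le M/2$.

There is a block $B'$ of $M^3$ consecutive arcs, disjoint from $B$, whose length is within $1$ of $M^3$. Indeed, tile the complement of $B$ by such blocks, leaving out fewer than $M^3$ arcs. Their mean length is $M^3+o(1)$, because the $k$ arcs have total length $k$. Sliding a block by one arc changes its length by at most $1$, so $B'$ exists.

Divide $B$ into $M+m$ equal arcs and $B'$ into $M^3-m$ equal arcs. For large $M$ the result is a point $\mathbf s'\in\cX$ with $\sum_{\rm new}(d_i'-1)^2\le2/M$. By \eqref{local},
\[
b_1(d_j-1)^2\le\max\cA-\cA(\mathbf s)+2b_2/M+o(1).
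\]
Since $M$ is arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmR}]
By Lemma \ref{gaps}, for large $\lambda$ the set $Y=\{\cA\ge\max\cA-b_1\delta^2/2\}$ lies in the interior of $\cX$. Moreover, a maximizer $\mathbf s$ has $d_j=1+o(1)$.

We join $\mathbf s$ to its shift inside $Y$. Let $|j|_k$ be the distance from $j$ to $k\Z$, and fix a large $M$. For $0\le\tau\le k/2+M$, define $\mathbf s^\tau$ by
\[
y(s_j^\tau)=y(s_j)+\varphi_jd_j,\qquad\varphi_j=\min\Big\{1,\max\Big\{0,\frac{\tau-|j|_k}M\Big\}\Big\}.
\]
This path starts at $\mathbf s$ and ends at its shift. The arcs of $\mathbf s^\tau$ have lengths $1+\varphi_{j+1}-\varphi_j+o(1)$, and all but $O(M)$ of them are arcs of $\mathbf s$. By \eqref{local}, $\cA(\mathbf s^\tau)\ge\max\cA-O(1/M)-o(1)$. So the path stays in $Y$ when $M$ and then $\lambda$ are large.

In the quotient of $\cX$ by the shift, this path is a noncontractible loop. If the maximizer were the only critical point in the quotient of $Y$, the deformation lemma would push the loop into a small ball around it, which is impossible. So there are two critical points that are not shifts of one another.

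By Lemma \ref{arcs} they give two different solutions, for each of which $|x|$ has exactly $k$ local maxima per period. Different values of $k$ give different solutions. Therefore
\[
N(\lambda)\ge2\big(\mathcal N(c_1)-\mathcal N(c_2)-1\big)
\]
for large $\lambda$. Finally, $\lambda^{-\kappa}\mathcal N(c)$ tends to $\frac{\sqrt q}{2\pi}\int_0^1|h|^\kappa$ as $c\to0$, and to $0$ as $c\to\infty$.
\end{proof}

\section{Some examples}\label{examples}

The first example shows that Theorem \ref{thmA}(a) does not extend to the plane.

\begin{prop}
For $0<\eps\le\frac12$, the only $1$-periodic solution of the planar equation $u''+u/|u|^3=(\eps,0)$ is the equilibrium.
\end{prop}

\begin{proof}
Let $u$ be a $1$-periodic solution, with energy $E=\frac12|u'|^2-|u|^{-1}-\eps u_1$. Use the Levi-Civita variables $u=(\xi+i\eta)^2$, $dt=|u|\,ds$. Then
\[
\ddot\xi=\tfrac E2\xi+\eps\xi^3,\qquad\ddot\eta=\tfrac E2\eta-\eps\eta^3 .
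\]
For some $S>0$ we have $(\xi,\eta)(s+S)=\pm(\xi,\eta)(s)$ and $\int_0^S(\xi^2+\eta^2)\,ds=1$.

If $\xi\equiv0$ or $\eta\equiv0$, then $u$ moves on a half-axis. There the force is an increasing function of the position, so $u$ is the equilibrium.

Otherwise, multiplying the first equation by $\xi$ and integrating shows that $E=-2\omega^2$ for some $\omega>0$. The energy relation becomes
\begin{equation}\label{LC}
(2\dot\xi^2+2\omega^2\xi^2-\eps\xi^4)+(2\dot\eta^2+2\omega^2\eta^2+\eps\eta^4)=1,
\end{equation}
and each bracket is constant. The polar angles $\phi$ of $(\dot\xi/\omega,\xi)$ and $\psi$ of $(\dot\eta/\omega,\eta)$ satisfy
\[
\dot\phi=\omega-\frac\eps\omega\,\xi^2\sin^2\phi,\qquad\dot\psi=\omega+\frac\eps\omega\,\eta^2\sin^2\psi .
\]
The increment of $\psi-\phi$ on $[0,S]$ is a positive multiple of $2\pi$ and is at most $\eps/\omega$. Hence $\omega\le\eps/2\pi$.

Let $\beta=\max\eta^2$. Consecutive zeros of $\eta$ are at a distance $S_0\le S$, and $S_0\ge\pi/\sqrt{\omega^2+\eps\beta}$ by Sturm comparison. Between them $|\eta|$ is concave, so $1\ge\beta S_0/3$. Thus $\beta^2\le\omega^2+\eps\beta$, which gives $\beta\le2\eps$.

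Evaluating each bracket in \eqref{LC} at a turning point, we obtain
\[
1\le\omega^4/\eps+2\omega^2\beta+\eps\beta^2<5\eps^3,
\]
a contradiction.
\end{proof}

The second example shows that neither the exponent nor the constant in the uniform estimate of Theorem \ref{thmR} can be increased. Its forcings have nonzero mean, and we do not know whether the estimate is optimal among forcings of zero mean.

\begin{prop}
Let $e$ be a unit vector, and suppose that $\gamma=\sqrt q\,\lambda^\kappa/2\pi$ is not an integer. There are forcings $h$ arbitrarily close to $-e$ in $C^1$ for which the repulsive problem has exactly $2\lfloor\gamma\rfloor+1$ periodic solutions.
\end{prop}

\begin{proof}
Take $h=-(1+\delta\varphi)e$, where $\varphi=\sum_{1\le j<\gamma}\eps^j\cos2\pi jt$. The component $w$ of a periodic solution orthogonal to $e$ satisfies $w''=w/|u|^{q+1}$, so it vanishes. Hence $u=re$, where $r>0$ and
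\[
r''=r^{-q}-\lambda(1+\delta\varphi).
\]
Integration gives $\int_0^1r^{-q}=\lambda$. So $r$ takes the value $\lambda^{-1/q}$, and $r'$ is bounded uniformly for small $\delta$. Then $\frac12r'^2+r^{1-q}/(q-1)$ is bounded too. Thus, as $\delta\to0$, all periodic solutions approach those for $\delta=0$.

For $\delta=0$, the periodic solutions are the equilibrium and, for each integer $1\le k<\gamma$, the circle of translates of an even solution $r_k$ of minimal period $1/k$. The equilibrium is nondegenerate because $\gamma\notin\Z$, and the circles are nondegenerate because $dT/dE\ne0$.

By the Lyapunov--Schmidt reduction, for small $\delta\ne0$ the solutions near the $k$-th circle correspond bijectively to the critical points of
\[
\tau\longmapsto\int_0^1\varphi(t)\,r_k(t-\tau)\,dt=\eps^k\big(\hat r_k\cos2\pi k\tau+O(\eps)\big)
\]
on $\R/k^{-1}\Z$, provided these are nondegenerate. Here $\hat r_k=\int_0^1r_k\cos2\pi kt\,dt$ is nonzero, since $r_k$ is strictly monotone on $[0,1/2k]$. For small $\eps$ there are exactly two critical points for each $k$, both nondegenerate. Now take $\delta$ small.
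\end{proof}

\section{The restricted $N$-body problem}\label{restricted}

Following \cite[\S7]{AH}, consider in $\R^3$ the equation
\begin{equation}\label{nbody}
z''=-\sum_{j=1}^{N-1}\frac{z-\lambda\gamma_j(t)}{|z-\lambda\gamma_j(t)|^3}+\lambda h(t),
\end{equation}
where the curves $\gamma_j$ are $1$-periodic and $\bar h=0$. For generic data and large $\lambda$, the lower bound in \cite{AH} is one plus twice the tunnel number of the link formed by the curves $H+\gamma_j$.

\begin{theorem}
Let $h\in C^1$ and $\gamma_j\in C^3$, with $\gamma_j(t)\ne\gamma_1(t)$ for all $t$ and all $j\ne1$. Assume that $\Gamma=H+\gamma_1$ satisfies $\int_0^1\Gamma'\wedge\Gamma''\ne0$. Then, for large $\lambda$, equation \eqref{nbody} has infinitely many $1$-periodic solutions without collisions.
\end{theorem}

\begin{proof}
Near the origin, $u=z-\lambda\gamma_1$ satisfies
\[
u''+\frac{u}{|u|^3}=p(t)+\nabla_uU(t,u),\qquad p=-\lambda\Gamma''+O(\lambda^{-2}),
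\]
where $U=O(|u|^2)$ is smooth in $u$ and $C^1$ in $t$. Fix $\lambda$ so large that either $\bar p\ne0$ or $\int_0^1P\wedge p\ne0$. Then $m\le2$ in Lemma \ref{normal}.

The potential $U$ adds a term $O(\sigma^3)$ to \eqref{scaled}. Its oscillating part is removed, with an error $O(\sigma^6)$, by the change generated by $\sigma^3$ times a primitive of that part along the Kepler flow, taken with the appropriate sign. What remains is an invariant term $O(\sigma^3)$, and it stays so under the changes in Lemma \ref{normal}, up to $O(\sigma^6)$.

We include this term in $\eps f_t$. Since $m\le2$, it does not affect the limit $f$, and the proof of Theorem \ref{thmA}(a) applies.
\end{proof}

\end{document}
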